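# High regularity of a projective curve is caused by a multisecant line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathbb P^r$ be a nondegenerate integral curve of degree $d$. Assume $n\ge 2d/3$ if $r=3$, and $n\ge(d-r+4)/2$ if $r\ge4$. We prove that $C$ is $n$-regular unless it has an $(n+1)$-secant line. Both bounds are optimal. This settles a problem of Gruson, Lazarsfeld and Peskine, for arbitrary singularities and in every characteristic.

## 1. Introduction

Throughout, $k$ is an algebraically closed field and $C\subset\mathbb P^r_k$, $r\ge3$, is a nondegenerate integral curve of degree $d$. The curve is *$n$-regular* if $H^i(\mathcal I_C(n-i))=0$ for all $i>0$, and $\operatorname{reg}C$ is the least such $n$. A line is *$s$-secant* if it meets $C$ in a scheme of length at least $s$.

The ideal of an $n$-regular curve is generated in degrees at most $n$, so such a curve has no $(n+1)$-secant line. Gruson, Lazarsfeld and Peskine [GLP, §4] conjectured that the converse holds for a long range of $n$, which for space curves is $n\ge 2d/3$. (We quote this range from memory. Nothing below depends on the exact wording, since we determine the optimal range for every $r$.)

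### Previous results

The best results known to us are the following.

* Gruson, Lazarsfeld and Peskine [GLP] proved that $C$ is $(d-r+2)$-regular. They proved the converse above for $n=d-r+1$ when $d\ge r+2$.
* D'Almeida [dA] treated the next value, $n=d-3$, for smooth complex space curves, with exceptions in low degree.
* Noma [N] improved the regularity bound for curves of positive arithmetic genus. For example, if $p_a\ge r-2$, then $C$ is $(d-2r+4)$-regular unless it is embedded by a complete linear system of degree $2p_a+2$. Better bounds for monomial curves are in [L, HT].
* For *finite schemes*, Lee, Park and Woo [LPW] showed that regularity above roughly half the degree is caused by a multisecant line.

Thus for space curves the converse was known only for $n\ge d-3$.

### New results

Put
$$
n_0(d,r)=\begin{cases}\lceil 2d/3\rceil & \text{if } r=3,\\ \lceil (d-r+4)/2\rceil & \text{if } r\ge 4.\end{cases}
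$$

**Theorem 1.** *Let $n\ge n_0(d,r)$. Then $C$ is $n$-regular if and only if it has no $(n+1)$-secant line.*

Equivalently, if $\ell(C)$ is the largest length of the intersection of $C$ with a line, then
$$\ell(C)\le\operatorname{reg}C\le\max\{\ell(C),\,n_0(d,r)\}.$$
In particular, a curve cut out set-theoretically by forms of degree $n\ge n_0(d,r)$ is $n$-regular.

**Theorem 2.** *Assume $d\ge7$ if $r=3$, $d\ge13$ if $r=4$, and $d\ge r+1$ if $r\ge5$. For $n=n_0(d,r)-1$, there is a smooth nondegenerate rational curve of degree $d$ in $\mathbb P^r$ that is not $n$-regular and has no $(n+1)$-secant line.*

### Method

The starting point is the method of Tanısalı and Wessel [TW] for squares of subspaces $V$ of a function field. They write a linear form annihilating $V^2$ as a combination of evaluations along a divisor, whose degree they call the weight. They then show that $V$ has dimension at most half the weight on that divisor [TW, Proposition 3.8].

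We apply this idea to $V^m$, where $V$ is the space of linear forms on $C$ and $m=n-1$. An annihilating form yields a finite subscheme $Z\subset C$ on which $V^i$ and $V^{m-i}$ are orthogonal. Orthogonality bounds the length of $Z$ from below, and Bézout's theorem bounds it from above. The two bounds are incompatible unless $Z$ lies on a line.

Several ingredients have older sources. Green and Lazarsfeld [GL] localized the failure of normal generation on a divisor. Lemma 3 is the familiar Cayley–Bacharach inequality; see [GKR]. The plane in Lemma 4 is found as in [BGM]. Section 4 adapts estimates of Castelnuovo, Eisenbud and Harris [H], using a differentiation argument in the spirit of Strano [S].

### Notation and cited tools

Let $S=k[x_0,\dots,x_r]$. For a subscheme $Y$, let $R_Y=S/I_Y$ and $h_Y(j)=\dim (R_Y)_j$, and put $\Delta h_Y(j)=h_Y(j)-h_Y(j-1)$. The curve $C$ is *ACM* if $H^1(\mathcal I_C(j))=0$ for all $j$. Complete intersections are ACM.

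We use three special cases of standard theorems [BH, §§4.2–4.3]. Let $B$ be a graded quotient of a polynomial ring over $k$, and let $s\ge1$.

* **Macaulay.** If $\dim B_s\le1$, then $\dim B_j\le 1$ for all $j\ge s$.
* **Gotzmann.** If the ideal defining $B$ is generated in degrees at most $s$ and $\dim B_s=\dim B_{s+1}=1$, then $\dim B_j=1$ for all $j\ge s$.
* **Green.** If $\dim B_s\le 2s$ and $y$ is a general linear form, then $\dim(B/yB)_s\le1$.

We also use the linear Kneser theorem of Hou, Leung and Xiang [HLX], in the following form. If $L/K$ is a separable extension of degree $d$ with no proper intermediate field, then any nonzero $K$-subspaces $U,U'\subset L$ satisfy
$$\dim UU'\ge\min\{d,\ \dim U+\dim U'-1\}.\tag{1}$$

## 2. Minimal dependent finite schemes

Fix $m\ge1$. A finite scheme $Z\subset\mathbb P^r$ is *$m$-dependent* if $h_Z(m)<\operatorname{length}Z$. It is an *$m$-circuit* if it is $m$-dependent and no proper subscheme is. Every $m$-dependent scheme contains an $m$-circuit.

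In this section $Z$ is an $m$-circuit of length $w$, and $\delta_j=\Delta h_Z(j)$. Choose a general linear form $x$. It vanishes nowhere on $Z$, so division by $x^j$ identifies $(R_Z)_j$ with a subspace $V_j$ of $A=H^0(\mathcal O_Z)$. We have $V_j\subset V_{j+1}$ and $V_iV_j=V_{i+j}$.

**Lemma 3.** *We have $h_Z(m)=w-1$. If $\psi\in A^*$ has kernel $V_m$, then the pairing $(a,b)\mapsto\psi(ab)$ on $A$ is nondegenerate. For $0\le i\le m$,*
$$\sum_{j=m-i+1}^{m}\delta_j\ \ge\ h_Z(i)-1.\tag{2}$$

*Proof.* The scheme $Z$ has a subscheme of length $w-1$, which is not $m$-dependent. Hence $h_Z(m)=w-1$.

The radical of the pairing is an ideal $\mathfrak a\subset\ker\psi$. So $\psi$ descends to a nonzero form on $A/\mathfrak a$ that kills the image of $V_m$. Thus $\operatorname{Spec}A/\mathfrak a$ is $m$-dependent, and $\mathfrak a=0$ by minimality.

Since $V_i$ and $V_{m-i}$ are orthogonal, $h_Z(i)+h_Z(m-i)\le w$. The left side of (2) equals $w-1-h_Z(m-i)$, so (2) follows. ∎

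Inequality (2) controls the last terms of the sequence $\delta$. The next lemma controls the middle terms, without assuming that $\delta$ is unimodal.

**Lemma 4.** *Let $i\ge1$ and $s\ge2$ satisfy $s+i\le m+1$, and suppose $\delta_s\le2s$. Then one of the following holds:*

*(a) $i\,\delta_s\ge h_Z(i)-1$;*

*(b) $i\,(\delta_s-s-1)\ge\dim\big(z\cdot(R_Z)_{i-1}\big)-1$ for some nonzero $z\in S_1$.*

*Proof.* Let $y$ be a second general linear form. The ring $B=R_Z/xR_Z$ has Hilbert function $\delta$. By Green's theorem, $\dim(B/yB)_s\le1$.

Suppose first that $(B/yB)_{s+1}=0$. Then $y:B_{j-1}\to B_j$ is surjective for all $j>s$, so $\delta_j\le\delta_s$ for $j\ge s$. Now (2) gives (a).

Suppose instead that $(B/yB)_{s+1}\neq0$. We prove (b) in three steps.

*A plane.* Let $J$ be the ideal generated by $(I_Z)_s$, and let $T=S/(J,x,y)$. Then $T_s=(B/yB)_s$ and $T_{s+1}\ne0$. By Macaulay and Gotzmann, $\dim T_j=1$ for all $j\ge s$. So $V(J)$ meets the general codimension two subspace $\{x=y=0\}$ in exactly one point. Hence $V(J)$ has dimension two, and its only two-dimensional component is a plane.

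Let $P\supset J$ be the ideal of this plane. Since $r\ge3$, we have $P_1\ne0$. The forms $x,y$ are independent modulo $P_1$, so $P\cap(x,y)=(x,y)P$. The surjection $T_s\to(S/(P,x,y))_s$ is an isomorphism, because both spaces have dimension one. Hence $P_s\subset J_s+(x,y)_s$, and therefore
$$P_s=J_s+xP_{s-1}+yP_{s-1}.\tag{3}$$

*Slow growth of the ideal of the plane.* Let $N=PR_Z$. Since $P$ is prime and contains $J$, we have $(I_Z)_j\subset P_j$ for $j\le s$. In these degrees $\dim N_j=h_Z(j)-\binom{j+2}2$. Thus
$$\dim N_s-\dim N_{s-1}=\delta_s-s-1.$$
The ideal $N$ is generated in degree one, so (3) gives $N_j=xN_{j-1}+yN_{j-1}$ for all $j\ge s$. Hence $\dim(N/xN)_j$ is nonincreasing for $j\ge s$. As $x$ is a nonzerodivisor on $N$,
$$\dim N_j-\dim N_{j-1}\le\delta_s-s-1\qquad(j\ge s).$$
Summing over $m-i+2\le j\le m+1$ gives
$$\dim N_{m+1}-\dim N_{m-i+1}\le i\,(\delta_s-s-1).\tag{4}$$

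*Orthogonality.* Regard the $N_j\subset V_j$ as an increasing chain of subspaces of $A$. Restrict the pairing of Lemma 3 to $N_{m+1}\times V_{i-1}$. Its left kernel contains $N_{m-i+1}$, so its rank is at most the left side of (4).

Take $0\neq z\in P_1$. Since $zV_m\subset N_{m+1}$, this rank is at least the rank of the pairing on $V_m\times zV_{i-1}$. The latter is at least $\dim zV_{i-1}-1$, because $V_m$ is a hyperplane and the pairing on $A$ is nondegenerate. This proves (b). ∎

## 3. The main argument

We need a simple form of Bézout's theorem. Let $Z\subset C$ be a finite subscheme of length $w$, possibly empty. If $U\ne0$ is a space of sections of $\mathcal O_C(j)$ vanishing on $Z$, then
$$\dim U\le jd-w+1.\tag{5}$$
Indeed, some nonzero member of $U$ also vanishes at $\dim U-1$ chosen points outside $Z$, and its zero scheme has length $jd$.

**Proposition 5.** *Let $n\ge2$ and $d\le2n+r-4$. Suppose there are real numbers $0<c\le4$ and $e\ge0$ such that*
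$$d=\frac{cn}2+e,\qquad h_C(i)\ge1+ei+\frac{c\,i(i+1)}2\quad\text{for all integers }0\le i\le \frac n2.\tag{6}$$
*If $H^1(\mathcal I_C(n-1))\ne0$, then $C$ has an $(n+1)$-secant line.*

*Proof.* Put $m=n-1$ and $R=R_C$. By hypothesis, some nonzero linear form $\varphi$ on $H^0(\mathcal O_C(m))$ annihilates $R_m$.

**Step 1: localizing $\varphi$.** Let $a=\lfloor m/2\rfloor$ and $b=m-a=\lfloor n/2\rfloor$. Since $a+1\ge n/2$, (6) and (5) give
$$h_C(a)+h_C(b)\ge2h_C(a)\ge2+2ea+ca(a+1)\ge2+ad>h^0(\mathcal O_C(a)).$$
Therefore the pairing
$$R_b\times \big(H^0(\mathcal O_C(a))/R_a\big)\to k,\qquad(F,\sigma)\mapsto\varphi(F\sigma),$$
has a nonzero element $F$ in its left kernel.

Let $Y\subset C$ be the finite zero scheme of $F$. The sections of $\mathcal O_C(m)$ vanishing on $Y$ form the space $F\cdot H^0(\mathcal O_C(a))$. If $Y$ were not $m$-dependent, we would have
$$H^0(\mathcal O_C(m))=R_m+F\cdot H^0(\mathcal O_C(a)),$$
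and so $\varphi=0$. Thus $Y$ contains an $m$-circuit $Z$. We use the notation of Section 2 for $Z$.

Let $t$ be the least degree of a form vanishing on $Z$ but not on $C$. Then
$$1\le t\le n/2,\qquad (R_Z)_j=R_j\quad\text{for }j<t.$$

**Step 2: the upper bound.** Apply (5) to $(I_Z/I_C)_t$. This gives $h_C(t)-h_Z(t)\le td-w+1$. Since $h_Z(m)=w-1$, we obtain
$$\sum_{j=t+1}^m\delta_j\ \le\ td-h_C(t).\tag{7}$$
By (6), it follows that
$$\sum_{j=t+1}^m\delta_j\ \le\ \frac{ct}2(m-t)-1.\tag{8}$$

**Step 3: $t=1$.** Suppose $t\ge2$. By (2) and (6),
$$\sum_{j=m-t+2}^m\delta_j\ \ge\ h_C(t-1)-1\ \ge\ \frac{ct}2(t-1).\tag{9}$$
We claim that
$$\delta_s\ge \frac{ct}2\qquad\text{for }t+1\le s\le m-t+1.\tag{10}$$
If $\delta_s>2s$, this is clear because $c\le4$. Otherwise apply Lemma 4 with $i=t-1$.

In case (a), $(t-1)\delta_s\ge h_C(t-1)-1\ge ct(t-1)/2$, which is (10).

In case (b), the form $z$ is nonzero in the domain $R$, and $R_Z$ agrees with $R$ in degrees below $t$. So $\dim z(R_Z)_{t-2}=h_C(t-2)$, and
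$$(t-1)(\delta_s-s-1)\ge h_C(t-2)-1\ge \frac{c(t-1)(t-2)}2.$$
Thus $\delta_s\ge ct/2+(s+1-c)$. Since $s+1\ge4\ge c$, this proves (10).

The range in (10) contains $m-2t+1\ge0$ integers. Adding (9) and (10) gives
$$\sum_{j=t+1}^m\delta_j\ge\frac{ct}2(m-t),$$
which contradicts (8).

**Step 4: $Z$ lies on a line.** Suppose not, so that $h_Z(1)\ge3$. By (2) with $i=1$, we have $\delta_m\ge2$. Macaulay's theorem for $R_Z/xR_Z$ then gives $\delta_j\ge2$ for $1\le j\le m$. Now (7) with $t=1$ yields
$$2(m-1)\le d-r-1.$$
This says $d\ge2n+r-3$, contrary to hypothesis.

So $Z$ lies on a line. An $m$-dependent subscheme of a line has length at least $m+2=n+1$. ∎

## 4. The Hilbert function of the curve

We now prove the estimates needed for (6).

Let $K=k(u_0,\dots,u_r)$ and $\xi=\sum u_ix_i$. Let $H=\{\xi=0\}\subset\mathbb P^r_K$ be the generic hyperplane, let $\Gamma=C_K\cap H$, and write $\gamma=h_\Gamma$. Geometrically, $\Gamma$ consists of $d$ reduced points.

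Consider the variety of pairs consisting of a point of $C$ and a linear form vanishing there. It is a vector bundle over $C$, hence irreducible. The same holds for ordered pairs of distinct points of $C$. So Galois acts doubly transitively on the $d$ points. In particular $\Gamma=\operatorname{Spec}L$, where $L/K$ is separable of degree $d$ and has no proper intermediate field.

Let $W_j\subset L$ consist of the restrictions of $G/x_0^j$ for $G\in S_j\otimes K$. Then $\dim W_j=\gamma(j)$ and $W_iW_j=W_{i+j}$. A section of $\mathcal O_{C_K}(1)$ vanishing on $\Gamma$ is a scalar multiple of $\xi$, so $\gamma(1)=r$. By (1),
$$\gamma(i+j)\ge\min\{d,\ \gamma(i)+\gamma(j)-1\},\qquad\gamma(j)\ge\min\{d,\ j(r-1)+1\}.\tag{11}$$
The ring $(R_C\otimes K)/(\xi)$ surjects onto $R_\Gamma$, so
$$\Delta h_C(j)\ge\gamma(j).\tag{12}$$
Equality holds exactly when every form of degree $j$ on $H$ vanishing on $\Gamma$ lifts to a form vanishing on $C_K$.

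These bounds suffice for $r\ge5$. For $r=3,4$ we need slightly more.

**Lemma 6.** *If $\gamma(2)<\min\{d,2r\}$, then $\Delta h_C(2)=\gamma(2)=2r-1$.*

*Proof.* By (11), $\gamma(2)=2r-1$. Let $Q\in(R_C)_2\otimes K$ vanish on $\Gamma$. Then $Q=\xi\sigma$ with $\sigma\in H^0(\mathcal O_C(1))\otimes K$. We must show that $\sigma$ is a linear form.

Apply $\partial_i=\partial/\partial u_i$ to the coefficients in $K$. This gives
$$x_i\sigma=\partial_iQ-\xi\,\partial_i\sigma.$$
Hence the element $\bar\sigma=(\sigma/x_0)|_\Gamma$ satisfies $\bar\sigma W_1\subset W_2$. If $\bar\sigma\notin W_1$, then (1) applied to $(W_1+K\bar\sigma)W_1=W_2$ gives $\gamma(2)\ge\min\{d,2r\}$, a contradiction.

So $\sigma$ agrees on $\Gamma$ with a linear form. The difference is a scalar multiple of $\xi$, and thus $\sigma$ is itself a linear form. ∎

**Lemma 7.** *Let $r\in\{3,4\}$. Suppose $C$ is not ACM and lies on no integral surface of degree $r-1$. Then for all $i\ge0$,*
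$$h_C(i)\ge1+\sum_{j=1}^i\min\{d,rj\}.$$

*Proof.* By (12), it would suffice to prove
$$\gamma(j)\ge\min\{d,rj\}\tag{13}$$
for all $j\ge1$. We prove this with one possible exception, which we treat separately. The case $j=1$ is known.

**Step 1: (13) holds for $j=2$.** Otherwise Lemma 6 gives $d\ge2r$ and $h_C(2)=3r$. If $r=3$, then $C$ lies on a quadric, which is excluded.

If $r=4$, then $C$ lies on three independent quadrics, all irreducible. Two of them meet in a complete intersection surface of degree $4$. A component containing $C$ is nondegenerate, so it has degree at least $3$, and hence degree $4$ by hypothesis. The surface is therefore integral. The third quadric cuts it in a complete intersection curve of degree $8\le d$ containing $C$. So $C$ equals this curve and is ACM, a contradiction.

**Step 2: a reduction.** Put $p=3$ if $r=3$, and $p=2$ if $r=4$. If $\gamma(p)\ge\min\{d,rp+1\}$, then (13) holds for $j\le p$. Moreover, (11) gives $\gamma(j+p)\ge\min\{d,\gamma(j)+rp\}$, so (13) follows for all $j$. We may therefore assume
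$$\gamma(p)\le rp\quad\text{and}\quad\gamma(p)<d.$$

**Step 3: $\Gamma$ lies on a complete intersection curve $E\subset H$ that is integral over $K$, has degree $r$, and has $h_E(j)=rj$ for $j\ge1$.**

If $r=3$, then $\gamma(2)=6$ and $\gamma(3)\le9$. So $\Gamma$ lies on a plane cubic $E$ but on no conic. As $\Gamma$ is integral, so is $E$.

If $r=4$, then $\gamma(2)=8<d$, so $\Gamma$ lies on a pencil of quadrics. They are irreducible over $K$, because $\Gamma$ is integral and spans $H$. They therefore cut out a complete intersection curve $E$ of degree $4$.

Suppose this $E$ is not integral. Then $\Gamma$ lies on a $K$-integral curve of degree at most $3$. The geometric components of that curve are conjugate and together span $H$. So its geometric support is a twisted cubic or a union of at most three lines. A twisted cubic would give $\gamma(2)\le7$. In the other case, one of the lines contains two of the $d$ points. By double transitivity, every line joining two of the points is then among these lines. This is impossible, since four non-coplanar points determine six lines.

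**Step 4: conclusion.** Let $s$ be the least integer with $rs\ge d$. Then $s\ge2$, since $d>\gamma(p)\ge r$. Bézout's theorem on $E$ gives $\gamma(j)=rj$ for $1\le j<s$. By (11), $\gamma(s)\ge\min\{d,rs-1\}$ and $\gamma(j)=d$ for $j>s$.

So (13) can fail only when $j=s$, $d=rs$ and $\gamma(s)=d-1$. Assume this happens. Then $s\ge3\ge p$ by Step 1, and some form $G$ of degree $s$ vanishes on $\Gamma$ but not on $E$.

If (12) is strict for some $1\le j\le s$, this makes up for the deficit of one, and the lemma follows. Otherwise $G$ and the equations of $E$ lift to $r-1$ forms vanishing on $C_K$. Their common zero scheme meets $H$ in a finite scheme, so it is a complete intersection curve of degree $rs=d$. It contains $C_K$ and hence equals $C_K$. Then $C$ is ACM, a contradiction. ∎

The curves excluded from Lemma 7 are easy to treat directly.

**Lemma 8.** *Let $r\in\{3,4\}$, and suppose $C$ lies on an integral surface $X$ of degree $r-1$. If $H^1(\mathcal I_C(m))\ne0$, then $C$ has an $(m+2)$-secant line.*

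*Proof.* By the classification of surfaces of minimal degree [EH], $X$ is a cone over a rational normal curve, a smooth quadric, or a smooth cubic scroll.

Suppose $X$ is a cone. Then $R_X=B[z]$, with $B$ a two-dimensional normal domain. Since $\operatorname{Cl}(B[z])=\operatorname{Cl}(B)$, the height one prime $I_C/I_X$ is isomorphic to $\mathfrak b[z]$ for a divisorial ideal $\mathfrak b$ of $B$. The module $\mathfrak b$ is reflexive, hence maximal Cohen–Macaulay. So $I_C/I_X$ has depth $3$ and $R_C$ has depth $2$. Thus $C$ is ACM, contrary to hypothesis.

Otherwise $X$ is the Hirzebruch surface $\pi:\mathbb F_\varepsilon\to\mathbb P^1$, with $\varepsilon=r-3$. Its fibres are lines, and so is a section $\Lambda$ with $\Lambda^2=-\varepsilon$. Let $\alpha$ and $\beta$ be the degrees of $\mathcal M=\mathcal O_X(m)(-C)$ on a fibre and on $\Lambda$.

If $C$ has no $(m+2)$-secant line, then $\alpha,\beta\ge-1$. Hence
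$$R^1\pi_*\mathcal M=0,\qquad \pi_*\mathcal M=\bigoplus_{i=0}^{\alpha}\mathcal O_{\mathbb P^1}(\beta+i\varepsilon),$$
and so $H^1(\mathcal M)=0$. Since $X$ is projectively normal, $H^1(\mathcal I_C(m))$ injects into $H^1(\mathcal M)$. This contradicts the hypothesis. ∎

## 5. Proof of Theorem 1

Let $n\ge n_0(d,r)$, and suppose $C$ is not $n$-regular. We must find an $(n+1)$-secant line.

Since $d\ge r$, we have $n\ge2$. Also $d\le2n+r-4$; for $r=3$ this follows from $d\le3n/2\le2n-1$. Now
$$(n-1)(r-1)+1-(2n+r-4)=(n-2)(r-3)\ge0,$$
so (11) gives $\gamma(j)=d$ for $j\ge n-1$. For these $j$, the map $\xi:H^1(\mathcal O_{C_K}(j-1))\to H^1(\mathcal O_{C_K}(j))$ is therefore injective. By Serre vanishing,
$$H^2(\mathcal I_C(n-2))=H^1(\mathcal O_C(n-2))=0.$$
For $i\ge3$ we have $H^i(\mathcal I_C(n-i))=H^i(\mathcal O_{\mathbb P^r}(n-i))=0$. Hence $H^1(\mathcal I_C(n-1))\neq0$, and in particular $C$ is not ACM.

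**Case $r\in\{3,4\}$.** By Lemma 8, we may assume that Lemma 7 applies. Take $c=2d/n$ and $e=0$. The hypothesis on $n$ says exactly that $c\le r$. For $1\le j\le n/2$ we have $cj\le\min\{d,rj\}$, so Lemma 7 gives (6).

**Case $r\ge5$ and $d\le2n$.** Take $c=2d/n\le4$ and $e=0$. For $1\le j\le n/2$, (11) and (12) give
$$\Delta h_C(j)\ge\min\{d,4j\}\ge cj.$$
Summing gives (6).

**Case $r\ge5$ and $d>2n$.** Take $c=4$ and $e=d-2n\le r-4$. For $1\le j\le n/2$ we have $4j+e\le d$. We also have $4j+e\le j(r-1)+1$, because $(j-1)(r-5)\ge0$. So $\Delta h_C(j)\ge4j+e$, and summing gives (6).

In every case, Proposition 5 provides the line. ∎

## 6. Proof of Theorem 2

Let $n=n_0(d,r)-1$. The assumptions on $d$ give $n\ge2r-2$ for $r=3,4$, and $n\ge2$ for $r\ge5$.

We use the following observation. Suppose a smooth rational curve $C$ meets a rational normal curve $T$ of degree $\rho<d$ in a scheme of length at least $\rho(n-1)+2$. A subscheme of exactly that length is $(n-1)$-dependent, because it lies on $T$. But it imposes independent conditions on $H^0(\mathcal O_C(n-1))$. Hence $H^1(\mathcal I_C(n-1))\ne0$, and $C$ is not $n$-regular.

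### The case $r\ge5$

Take coprime binary forms $f,g$ of degrees $d-r+3$ and $d-2$. The map
$$(u:v)\mapsto(gu^2:guv:gv^2:fu^{r-3}:fu^{r-4}v:\dots:fv^{r-3})$$
parametrizes a section $C$ of the smooth scroll $S(2,r-3)$. It has degree $d$, and it is nondegenerate because $\deg f>2$.

The curve meets the directrix conic in length $d-r+3\ge2n$, so it is not $n$-regular. The scroll is cut out by quadrics, and its only lines are the rulings, each of which meets $C$ once. So $C$ has no trisecant line.

### The case $r\in\{3,4\}$

Choose $q\in k^*$ with $q^i\ne1$ for $1\le i\le r$. Let $f,g$ be general binary forms of degree $d-r$, and define $\nu:\mathbb P^1\to\mathbb P^r$ by
$$x_i=u^iv^{r-i}(f+q^ig),\qquad0\le i\le r.$$
These forms have no common zero. Linear forms pull back to $fa+ga'$, where $a$ is a binary form of degree $r$ and $a'(u,v)=a(qu,v)$. Since $f,g$ are coprime of degree greater than $r$, the image $C$ is nondegenerate.

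Let $T$ be the standard rational normal curve of degree $r$. For $0\le i<j\le r-1$, its equations pull back to
$$x_ix_{j+1}-x_{i+1}x_j=(1-q)(q^i-q^j)\,u^{i+j+1}v^{2r-1-i-j}fg.$$
So $\nu^{-1}(T)$ is the divisor $D$ of $u^2v^2fg$, which has degree $2d-2r+4$.

*The map $\nu$ is an embedding.* Away from $D$, ratios of these quadrics recover $u/v$. A zero $\alpha$ of $g$, a zero $\beta$ of $f$, and the points $0,\infty$ map to the points of $T$ with parameters $\alpha,q\beta,0,\infty$. These are all distinct, since $f,g$ are general. The map is immersive at the zeros of $fg$, because $D$ is reduced there. It is immersive at $0$ and $\infty$, where $x_1/x_0$ and $x_{r-1}/x_r$ are local parameters.

*The curve is not $n$-regular.* We have $n=\lfloor(2d-1)/3\rfloor$ for $r=3$, and $n=\lfloor(d-1)/2\rfloor$ for $r=4$. In both cases $\deg D\ge r(n-1)+2$, so the observation applies.

*The curve has no $(n+1)$-secant line.* Given a line, take a pencil of linear forms vanishing on it. Choose a basis $a,b$ of the corresponding pencil of binary forms, with orders $i<j$ at $u=0$. The form $\Theta=ab'-a'b$ has degree $2r$. It is nonzero and has order $i+j$ at $u=0$, since $q^i\ne q^j$.

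The form $G=\gcd(fa+ga',\,fb+gb')$ divides both $f\Theta$ and $g\Theta$, so it divides $\Theta$. Its order at $u=0$ is $i<i+j$. The same argument applies at $v=0$, so $uvG$ divides $\Theta$. The line therefore meets $C$ in length at most $\deg G\le2r-2\le n$. ∎
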